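\documentclass[oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\half}[1]{\lfloor #1/2\rfloor}
\newcommand{\leg}[2]{\left(\frac{#1}{#2}\right)}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Inf}{Inf}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{MainTheorems}{Theorem}
\renewcommand{\theMainTheorems}{\Alph{MainTheorems}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
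\newtheorem{ex}[theorem]{Example}

\title{Classifying representation spheres up to equivariant homotopy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Non-isomorphic real representations of a finite group \(G\) can have unit spheres that are \(G\)-homotopy equivalent. For free actions, a single classical congruence decides when this happens. The aim of this paper is to decide it for all real representations of all finite groups.

For each representation \(V\) and each \(k\) prime to \(|G|\), we construct a \(G\)-map from the sphere of \(V\) to that of its Galois conjugate \(\psi^kV\) whose degree on \(H\)-fixed points is \(\pm k^{\lfloor \dim V^H/2\rfloor}\) for every subgroup \(H\). The construction uses quadratic Gauss sums in the Burnside ring. It leads to a classification with one explicit congruence for each orbit type. We also find generators for all stable equivalences between representation spheres, and we prove that stable and unstable equivalence agree for every abelian-by-supersolvable group. We end with examples.
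\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let \(G\) be a finite group. Two real representations \(V\) and \(W\) are \emph{homotopy equivalent}, written \(V\simeq W\), if their unit spheres \(S(V)\) and \(S(W)\) are \(G\)-homotopy equivalent. They are \emph{stably equivalent} if \(V\oplus U\simeq W\oplus U\) for some representation \(U\). The homotopy classification problem asks when these relations hold.

The first case is that of a cyclic group of order \(n\) acting freely by rotations. If the rotation numbers of \(W\) are obtained from those of \(V\) by multiplying by \(k_1,\dots,k_r\), then
\begin{equation}\label{eq:lens}
V\simeq W\quad\Longleftrightarrow\quad k_1\cdots k_r\equiv\pm1 \pmod n .
\end{equation}
This underlies Whitehead's classification of lens spaces \cite{Wh}. The study of other actions began with Atiyah and Tall \cite{AT} and Lee and Wasserman \cite{LW}. Kawakubo \cite{Ka} solved the problem for abelian groups, and tom Dieck \cite{tD78} solved the stable problem for \(p\)-groups.

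For an arbitrary group, the theory of tom Dieck and Petrie \cite{tDP} and its unstable form, due to Laitinen \cite{La}, reduce the problem to knowing the fixed point degrees of one suitable map \(S(V)\to S(W)\). For sums of monomial complex representations such a map can be written down. In general there is no evident map. The difficulty is greatest for representations of real type, whose fixed spaces can have odd dimension and have no preferred orientation. In this paper we determine the degrees in all cases, and so extend \eqref{eq:lens} to every real representation of every finite group.

\subsection{Main results}
For \(k\) prime to \(|G|\), let \(\psi^kV\) be the representation with character \(g\mapsto\chi_V(g^k)\). We call it a \emph{Galois conjugate} of \(V\). Our first result is proved in Section \ref{sec:maps}.

\begin{MainTheorems}\label{thm:A}
Let \(V\) be a real representation of \(G\) and let \(k\) be a positive integer prime to \(|G|\). There is a \(G\)-map \(f\colon S(V)\to S(\psi^kV)\) such that
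\[
\deg f^H=\pm k^{\half{\dim V^H}}\qquad\text{for every subgroup } H\subseteq G.
\]
\end{MainTheorems}

Stably equivalent representations have fixed spaces of equal dimensions, and this forces their irreducible summands to be Galois conjugate in pairs (Lemma \ref{lem:galois}). So the next theorem covers every case. Let \(\Iso(V)\) be the poset of isotropy groups of vectors in \(V\), which includes \(G\), and let \(\mu_V\) be its M\"obius function.

\begin{MainTheorems}\label{thm:B}
Let \(V=\bigoplus_iV_i\) and \(W=\bigoplus_i\psi^{k_i}V_i\) be real representations of \(G\), where the \(k_i\) are positive integers prime to \(|G|\). Put
\[
D(H)=\prod_i k_i^{\half{\dim V_i^H}}.
\]
Then \(V\simeq W\) if and only if there is a conjugation invariant function \(\epsilon\colon\Iso(V)\to\{\pm1\}\) such that, for every \(H\in\Iso(V)\),
\[
\sum_{H\subseteq K\in\Iso(V)}\mu_V(H,K)\,\epsilon(K)\,D(K)\equiv0\pmod{|N_G(H)/H|}.
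\]
The same statement, with \(\Iso(V)\) replaced by the poset of all subgroups of \(G\), characterises stable equivalence.
\end{MainTheorems}

For a free action, \(\Iso(V)\) has two elements and we recover \eqref{eq:lens}.

In Section \ref{sec:generators} we ask where the equivalences come from. Let \(RO_h(G)\subseteq RO(G)\) be the group of differences \(V-W\) with \(V\simeq W\). Call a group \emph{cyclotomic} if it has a cyclic normal subgroup equal to its own centraliser. A group is \emph{hyperelementary} if it has a cyclic normal subgroup of prime power index. For an irreducible representation \(R\) of a group \(B\), put
\[
\Gamma(R)=\{k\in(\Z/|B|)^\times\mid R\simeq\psi^kR\}.
\]
This is a subgroup, and Theorem \ref{thm:B} computes it.

\begin{MainTheorems}\label{thm:C}
For every finite group \(G\), the group \(RO_h(G)\) is generated by the elements \(\Ind_K^G\Inf_{K/N}^K(y)\), where \(K/N\) is a hyperelementary cyclotomic subquotient of \(G\), and \(y\) is one of
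\[
R+\psi^{kl}R-\psi^kR-\psi^lR\quad(k,l\text{ prime to }|K/N|),\qquad\qquad \psi^kR-R\quad(k\in\Gamma(R))
\]
for a faithful irreducible real representation \(R\) of \(K/N\).
\end{MainTheorems}

A group is \emph{abelian-by-supersolvable} if it has an abelian normal subgroup with supersolvable quotient. All metabelian groups and all supersolvable groups are of this kind. For these groups the classification splits into one problem for each Galois class of irreducible representations.

\begin{MainTheorems}\label{thm:D}
Let \(G\) be abelian-by-supersolvable and let \(R_1,\dots,R_s\) represent the Galois classes of irreducible real representations. Write
\[
V=\bigoplus_{i=1}^s\bigoplus_{j=1}^{v_i}\psi^{k_{ij}}R_i,\qquad W=\bigoplus_{i=1}^s\bigoplus_{j=1}^{w_i}\psi^{l_{ij}}R_i .
\]
The following are equivalent.
\begin{enumerate}
\item \(V\simeq W\).
\item \(V\) and \(W\) are stably equivalent.
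\item For every \(i\) we have \(v_i=w_i\) and \(\prod_j l_{ij}k_{ij}^{-1}\in\Gamma(R_i)\).
\end{enumerate}
\end{MainTheorems}

The equivalence of (1) and (2) is called the cancellation law. It was known for nilpotent groups and for groups of odd order, see Laitinen \cite{La} and Traczyk \cite{Tr}. We make no claim about cancellation for arbitrary groups, where Theorem \ref{thm:B} gives separate stable and unstable criteria.

\subsection{Connection to equivariant stable homotopy theory}
The group \(RO_h(G)\) is the kernel of the map \(V\mapsto S^V\) from \(RO(G)\) to the Picard group of the \(G\)-equivariant stable homotopy category, which is studied in \cite{tDP, FLM}. Theorems \ref{thm:B} and \ref{thm:C} give equations and generators for this kernel. Equivalently, they list the periodicities \(S^V\simeq S^W\) shared by all \(RO(G)\)-graded cohomology theories.

Theorem \ref{thm:A} is an exact and unstable form of the equivariant Adams conjecture over a point. The existence of maps with degrees prime to \(|G|\) is known \cite{LW, tD78}, and McClure \cite{Mc} treats the conjecture for bundles. To our knowledge, the formula for the degrees is new for representations of real type.

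Our proof starts from two standard ideas. We reduce to planes by an induction theorem, and we follow the action of a Galois automorphism, as Sullivan \cite{Su} does for the Adams conjecture. The new step is to account for the fixed spaces of odd dimension. They contribute both a power of \(k\) and a sign, and Section \ref{sec:gauss} shows that the two together form an element of the Burnside ring.

The unstable criterion takes place in the part of the Burnside ring spanned by the orbits that occur in \(V\). This is a generalised Burnside ring in the sense of Yoshida \cite{Yo}, and an incomplete Burnside ring in the sense of Barnes, Hill and K\k{e}dziorek \cite{BHK}. We use the description of its marks by a closure operator on subgroups, as in \cite[Section 3]{BHK}. The reduction to cyclotomic groups follows the methods of Hambleton, Taylor and Williams \cite{HTW} and of Olivieri, del R\'io and Sim\'on \cite{ORS}.

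\subsection{Notation}
Throughout, \(G\) is a finite group of order \(m\), and \(W_GH=N_G(H)/H\). Representations are finite dimensional, real and orthogonal unless we say otherwise. We extend a map \(S(V)\to S(W)\) radially to a map \(V\to W\), so that maps have direct sums. Its degree is that of the induced map of one-point compactifications. In particular, the map between empty spheres has degree \(1\).

\section{Background}

\subsection{The Burnside ring}
Let \(C(G)\) be the ring of conjugation invariant functions from the subgroups of \(G\) to \(\Z\). We regard the Burnside ring \(A(G)\) as a subring of \(C(G)\), by sending a finite \(G\)-set \(X\) to the function \(H\mapsto|X^H|\). We use three standard facts, for which see \cite{tD79, tD87}.
\begin{itemize}
\item We have \(mC(G)\subseteq A(G)\). Hence membership of \(A(G)\) depends only on the values of a function modulo \(m\).
\item For a \(G\)-map \(f\colon S(V)\to S(V)\), the function \(H\mapsto\deg f^H\) lies in \(A(G)\). In particular, so does \(H\mapsto(-1)^{\dim V^H}\).
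\item If \(\dim V^H=\dim W^H\) for all \(H\), then a \(G\)-map \(f\colon S(V)\to S(W)\) is a \(G\)-homotopy equivalence if and only if \(\deg f^H=\pm1\) for all \(H\).
\end{itemize}

\begin{lemma}\label{lem:burnside}
Let \(a\in A(G)\).
\begin{enumerate}
\item If \(a\) vanishes on all subgroups that properly contain \(H\), then \(|W_GH|\) divides \(a(H)\).
\item Suppose that the values of \(a\) are prime to \(m\). If \(c\in C(G)\) and \(ac\in A(G)\), then \(c\in A(G)\).
\end{enumerate}
\end{lemma}
\begin{proof}
Write \(a=\sum_{(K)}n_K[G/K]\). If \(K\) is maximal subject to \(K\supseteq H\) and \(n_K\neq0\), then \(a(K)=n_K|W_GK|\neq0\). Under the hypothesis of (1) this forces \(K=H\), so \(a(H)=n_H|W_GH|\). For (2), choose \(r\geq1\) with \(a^r\equiv1\pmod m\). Then \(c\equiv a^{r-1}(ac)\pmod m\).
\end{proof}

\subsection{Isotropy groups}
Fix a representation \(V\). For a subgroup \(H\), let \(\overline H\) be the pointwise stabiliser of \(V^H\). It is the isotropy group of a generic vector of \(V^H\), and it is the smallest member of \(\Iso(V)\) that contains \(H\). Note that \(V^{\overline H}=V^H\), and that \(\overline H=G\) when \(V^H=0\).

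\begin{definition}
A function \(c\in C(G)\) is \emph{\(V\)-constant} if \(c(H)=c(\overline H)\) for all \(H\). We write \(A^V(G)\) for the ring of \(V\)-constant elements of \(A(G)\).
\end{definition}

\begin{proposition}\label{prop:mobius}
Let \(c\in C(G)\) be \(V\)-constant, and for \(H\in\Iso(V)\) put
\[
b(H)=\sum_{H\subseteq K\in\Iso(V)}\mu_V(H,K)c(K).
\]
Then \(c\in A(G)\) if and only if \(|W_GH|\) divides \(b(H)\) for all \(H\in\Iso(V)\).
\end{proposition}
\begin{proof}
Consider the element \(x=\sum_{(H)}b(H)|W_GH|^{-1}[G/H]\) of \(A(G)\otimes\Q\), where the sum is over the conjugacy classes in \(\Iso(V)\). The number \(|(G/H)^J|\) is \(|W_GH|\) times the number of conjugates of \(H\) that contain \(J\). An isotropy group contains \(J\) exactly when it contains \(\overline J\). So M\"obius inversion gives
\[
x(J)=\sum_{\overline J\subseteq H\in\Iso(V)}b(H)=c(\overline J)=c(J).
\]
Thus \(c=x\), and \(x\) lies in \(A(G)\) exactly when its coefficients are integers.
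\end{proof}

\subsection{Degrees of equivariant maps}
We say that \(V\) and \(W\) have \emph{the same dimension function} if \(\dim V^H=\dim W^H\) for all \(H\). They then have the same isotropy groups and the same operator \(H\mapsto\overline H\). Stably equivalent representations have the same dimension function. The next lemma is well known, see \cite{LW}.

\begin{lemma}\label{lem:galois}
Two representations have the same dimension function if and only if they contain the same number of irreducible summands from each Galois class.
\end{lemma}
\begin{proof}
Galois conjugates have the same dimension function. Conversely, suppose that \(V\) and \(W\) have the same dimension function. Then \(\chi_V-\chi_W\) is orthogonal to all permutation characters. By Artin's induction theorem it is orthogonal to all rational valued characters. Apply this to the sum of the characters in one Galois class, noting that these characters are orthogonal and have equal norms.
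\end{proof}

A \emph{relative orientation} of two real vector spaces of equal dimension is an orientation of each, taken up to reversing both. For two zero spaces we always use the one for which the unique map has degree \(1\).

\begin{definition}
Let \(V\) and \(W\) have the same dimension function. An \emph{orientation} of \((V,W)\) is a choice of relative orientation of \(V^H\) and \(W^H\) for every \(H\), which depends only on \(\overline H\) and is preserved by the action of \(G\).
\end{definition}

Given an orientation, each \(G\)-map \(f\colon S(V)\to S(W)\) has a \(V\)-constant \emph{degree function} \(\deg f\in C(G)\), namely \(H\mapsto\deg f^H\). Orientations can be added, and \((U,U)\) has an obvious orientation. We call \(f\) \emph{good} if the values of \(\deg f\) are prime to \(m\).

We need the following form of the equivariant Hopf theorem. It is close to results in \cite{La} and \cite[Chapter II]{tD87}, and we include the proof.

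\begin{proposition}\label{prop:hopf}
Let \((V,W)\) be oriented, and let \(g\colon S(W\oplus U)\to S(V\oplus U)\) be a good map with degree function \(e\). Let \(c\in C(G)\) be \(V\)-constant, with \(c(H)=1\) if \(V^H=0\) and \(c(H)=\pm1\) if \(\dim V^H=1\). Then \(c\) is the degree function of a \(G\)-map \(S(V)\to S(W)\) if and only if \(ec\in A(G)\).
\end{proposition}
\begin{proof}
For every \(G\)-map \(h\colon S(V)\to S(W)\), the self-map \(g\circ(h\oplus1)\) shows that \(e\deg h\in A(G)\). This proves necessity.

Suppose that \(ec\in A(G)\). Give \(S(V)\) a \(G\)-CW structure. A cell \(G/L\times D^i\) has \(i\leq\dim S(W^L)\), so there is no obstruction to extending a \(G\)-map into \(S(W)\) over it. We correct the degrees one orbit type at a time, starting from the largest isotropy groups.

Let \(H\) be the next isotropy group of \(S(V)\), and let \(h\colon S(V)\to S(W)\) have the right degrees at the types already treated. Since \(c\) is \(V\)-constant, \(\deg h^K=c(K)\) for all \(K\supsetneq H\). We will alter \(h^H\), as a \(W_GH\)-map, at points whose isotropy group is exactly \(H\). We then extend it equivariantly, keep \(h\) on the earlier orbit types, and extend again over the rest of \(S(V)\).

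The group \(W_GH\) preserves the relative orientation of \(V^H\) and \(W^H\). If \(\dim V^H=1\), both bijections \(S(V^H)\to S(W^H)\) are therefore equivariant, and we take the one of degree \(c(H)\).

If \(\dim V^H\geq2\), apply Lemma \ref{lem:burnside}(1) to \(e(\deg h-c)\in A(G)\). As \(e(H)\) is prime to \(m\), we get \(\deg h^H\equiv c(H)\pmod{|W_GH|}\). Choose a small top dimensional disc in \(S(V^H)\) whose translates under \(W_GH\) are disjoint. On this disc, add a map of degree \(r\) to \(h^H\) by pinching, and do the same equivariantly on the translates. All translates contribute with the same sign, so the degree changes by \(r|W_GH|\). A suitable \(r\) gives the degree \(c(H)\).
\end{proof}

\section{Gauss sums in the Burnside ring}\label{sec:gauss}

In this section \(q\equiv1\pmod4\) is a prime that does not divide \(m\), and \(\leg{\cdot}{q}\) is the Legendre symbol.

\begin{definition}
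A \emph{permuted sum} is a representation \(U\) with an orthogonal decomposition \(U=\bigoplus_{t\in T}L_t\), where \(T\) is a finite \(G\)-set and \(gL_t=L_{gt}\). For a subgroup \(H\), write \(H_t\) for the stabiliser of \(t\) in \(H\). Call the orbit \(Ht\) \emph{odd} if \(\dim L_t^{H_t}\) is odd. Let \(\rho(H)\) be the number of odd orbits, and let \(j(H)\) be the product of their lengths.
\end{definition}

Since \(U^H\cong\bigoplus_{t\in H\backslash T}L_t^{H_t}\), we have
\begin{equation}\label{eq:floor}
\half{\dim U^H}=\half{\rho(H)}+\sum_{t\in H\backslash T}\half{\dim L_t^{H_t}}.
\end{equation}
So \(\half{\rho(H)}\) measures how far the exponent in Theorem \ref{thm:A} is from respecting sums and induction. The next result says that the Burnside ring absorbs this error, provided that we include the right sign.

\begin{proposition}\label{prop:gauss}
For every permuted sum, the function
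\[
a(H)=\leg{j(H)}{q}\,q^{\half{\rho(H)}}
\]
lies in \(A(G)\).
\end{proposition}
\begin{proof}
Let \(\zeta=e^{2\pi i/q}\). The Gauss sum \(\sum_{x\in\Z/q}\zeta^{x^2}\) equals \(\sqrt q\), and \(\omega=(1+\sqrt q)/2\) lies in \(\Z[\zeta]\). For \(r\) prime to \(q\), the automorphism \(\tau_r\colon\zeta\mapsto\zeta^r\) sends \(\sqrt q\) to \(\leg rq\sqrt q\).

For \(t\in T\), let \(u_t\in A(G_t)\) be the function \(J\mapsto(-1)^{\dim L_t^J}\), and put
\[
\gamma_t=\omega+(1-\omega)u_t\in A(G_t)\otimes\Z[\zeta].
\]
Then \(\gamma_t(J)\) is \(1\) if \(\dim L_t^J\) is even, and \(\sqrt q\) if it is odd. Write \(\gamma_t\) as an integral combination of terms \([G_t/M]\zeta^s\), and add multiples of \(m\) to make the coefficients non-negative. This gives a finite \(G_t\)-set \(X_t\) and an invariant function \(w\colon X_t\to\Z/q\) such that
\[
\sum_{x\in X_t^J}\zeta^{w(x)}\equiv\gamma_t(J)\pmod{m\Z[\zeta]}\qquad\text{for all } J\subseteq G_t.
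\]
We make this choice for one \(t\) in each \(G\)-orbit and induce up to \(G\). The result is a map of finite \(G\)-sets \(X\to T\) with fibres \(X_t\), together with a \(G\)-invariant function \(w\) on \(X\).

Let \(Y\) be the \(G\)-set of sections of \(X\to T\), and put \(w(y)=\sum_{t\in T}w(y(t))\). This function is \(G\)-invariant, so its fibres \(Y_s=w^{-1}(s)\) are \(G\)-sets. A section fixed by \(H\) amounts to a point \(y(t)\in X_t^{H_t}\) for one \(t\) in each \(H\)-orbit, and that orbit contributes \(|Ht|\,w(y(t))\) to \(w(y)\). Therefore
\begin{equation}\label{eq:gauss}
\sum_{s\in\Z/q}|Y_s^H|\,\zeta^s\equiv\prod_{t\in H\backslash T}\tau_{|Ht|}\big(\gamma_t(H_t)\big)=\leg{j(H)}{q}(\sqrt q)^{\rho(H)}\pmod{m\Z[\zeta]}.
\end{equation}

The subgroup \(\Z+\Z\omega\) is the ring of integers of \(\Q(\sqrt q)\), so it is a direct summand of the abelian group \(\Z[\zeta]\). Choose an additive map \(\lambda\colon\Z[\zeta]\to\Z\) with \(\lambda(1)=\lambda(\omega)=1\). Then \(\lambda(\sqrt q)=1\), and so \(\lambda((\sqrt q)^r)=q^{\half r}\) for all \(r\geq0\). Applying \(\lambda\) to \eqref{eq:gauss} shows that \(a\) is congruent modulo \(m\) to \(\sum_s\lambda(\zeta^s)[Y_s]\in A(G)\).
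\end{proof}

\begin{notation}
For a representation \(V\), let \(\theta_V\in C(G)\) be the function \(H\mapsto q^{\half{\dim V^H}}\).
\end{notation}

\begin{corollary}\label{cor:sum}
For any \(V\) and \(U\), there is an element \(a\in A(G)\), with values prime to \(m\), such that \(\theta_{V\oplus U}=a\,\theta_V\theta_U\).
\end{corollary}
\begin{proof}
Take \(T\) to consist of two fixed points, and combine \eqref{eq:floor} with Proposition \ref{prop:gauss}.
\end{proof}

\section{Maps to a Galois conjugate}\label{sec:maps}

We keep the prime \(q\), and we fix an automorphism \(\sigma\) of \(\overline\Q\) that raises the \(4m\)-th roots of unity to the power \(q\). Then \(\sigma(i)=i\). On \(\Q(e^{2\pi i/4m})\) the automorphism \(\sigma\) is the Frobenius element at \(q\). For a divisor \(r\) of \(m\), this field contains \(\sqrt r\), and so
\begin{equation}\label{eq:root}
\sigma(\sqrt r)=\leg rq\sqrt r .
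\end{equation}

\subsection{The Galois orientation}
Let \(E\subset\R\) be the field of totally real algebraic numbers. It is preserved by \(\sigma\), and its totally positive elements have square roots in \(E\). Hence the Gram--Schmidt process gives every subspace of \(E^n\) an orthonormal basis.

\begin{definition}
An \emph{\(E\)-representation} is an invariant subspace \(V\subseteq E^n\) for a homomorphism \(G\to O_n(E)\). Applying \(\sigma\) to the subspace and to the matrices gives an \(E\)-representation \(V^\sigma\). We use the same letters for the real spans of \(V\) and \(V^\sigma\).
\end{definition}

As a real representation, \(V^\sigma\) is isomorphic to \(\psi^qV\).

\begin{definition}
The \emph{Galois orientation} of \((V,V^\sigma)\) is defined as follows. Choose an orthonormal basis \(b\) of \(V^H\) over \(E\). Orient \(V^H\) by \(b\), and orient \((V^\sigma)^H\) by \(\sigma(b)\).
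\end{definition}

Two such bases differ by a matrix of determinant \(\pm1\), and \(\sigma\) fixes this determinant. So the relative orientation depends only on the subspace \(V^H\). For the same reason it is compatible with orthogonal sums and with isometries defined over \(E\), including the elements of \(G\). All degrees in this section refer to Galois orientations.

\begin{lemma}\label{lem:embed}
Let \(U\) and \(U'\) be \(E\)-representations. If the real representation \(U\) embeds in \(U'\), then there is an isometric \(G\)-embedding defined over \(E\).
\end{lemma}
\begin{proof}
The \(G\)-maps defined over \(E\) are dense in the real ones, so one of them, \(\phi\), is injective. In an orthonormal basis over \(E\), the matrix \(\phi^*\phi\) and all its Galois conjugates are symmetric and positive definite. Its eigenvalues are therefore totally positive elements of \(E\). Thus \((\phi^*\phi)^{-1/2}\) is a polynomial in \(\phi^*\phi\) with coefficients in \(E\), and \(\phi(\phi^*\phi)^{-1/2}\) is the required embedding.
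\end{proof}

\subsection{Sums of lines and planes}
A representation \(L\) of dimension at most two of a subgroup \(K\subseteq G\) has a standard form as an \(E\)-representation. In dimension one, \(K\) acts by signs. In dimension two we identify \(L\) with \(\CC\), so that \(K\) acts by maps \(z\mapsto\xi z\) and \(z\mapsto\xi\overline z\) with \(\xi^m=1\).

\begin{lemma}\label{lem:plane}
For such an \(L\), there is a \(K\)-map \(S(L)\to S(L^\sigma)\) with degree function \(\theta_L\). There is also a \(K\)-map \(S(L^\sigma)\to S(L)\) whose degrees are prime to \(m\).
\end{lemma}
\begin{proof}
In dimension one we take the identity. In dimension two, the action on \(L^\sigma\) is obtained by replacing each \(\xi\) by \(\xi^q\), so \(z\mapsto z^q\) is equivariant. Its degree on the whole circle is \(q\). A fixed line is the axis of a reflection \(z\mapsto\xi\overline z\), and is spanned by a root of unity \(z_0\) with \(z_0^2=\xi\). Applying \(\sigma\) to the two real coordinates of \(z_0\) gives those of \(z_0^q\). So the degree on this line is \(+1\).

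For the second map take \(z\mapsto z^l\), where \(l>0\) and \(lq\equiv1\pmod{2m}\). Its degrees are \(l\) or \(\pm1\).
\end{proof}

\begin{proposition}\label{prop:monomial}
Let \(U\) be an orthogonal sum of \(E\)-representations \(\Ind_K^GL\), with each \(L\) of dimension at most two and in standard form. There are good maps
\[
f\colon S(U)\to S(U^\sigma)\qquad\text{and}\qquad g\colon S(U^\sigma)\to S(U),
\]
and an element \(a\in A(G)\) with values prime to \(m\), such that \(\theta_U=a\deg f\).
\end{proposition}
\begin{proof}
Write \(U\) as a permuted sum \(\bigoplus_{t\in T}L_t\) of lines and planes. For one \(t\) in each \(G\)-orbit take the maps of Lemma \ref{lem:plane}, and move them to the other summands by the action of \(G\). Their direct sums are \(G\)-maps \(f\) and \(g\). On \(H\)-fixed points, each is a direct sum over \(t\in H\backslash T\) of maps on \(H_t\)-fixed points. So both are good.

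It remains to find the signs in \(\deg f\). Let an orbit \(Ht\) have length \(r\), and let \(b_1,\dots,b_d\) be an orthonormal basis of \(L_t^{H_t}\) over \(E\). The corresponding summand of \(U^H\) has the orthonormal basis
\[
\frac1{\sqrt r}\sum_{h\in H/H_t}hb_1,\quad\dots,\quad\frac1{\sqrt r}\sum_{h\in H/H_t}hb_d .
\]
By \eqref{eq:root}, the image of this basis under \(\sigma\) is \(\leg rq\) times the basis built in the same way from \(\sigma(b_1),\dots,\sigma(b_d)\). So the orbit contributes the factor \(\leg rq^dq^{\half d}\), and
\[
\deg f^H=\leg{j(H)}q\prod_{t\in H\backslash T}q^{\half{\dim L_t^{H_t}}}.
\]
By \eqref{eq:floor}, we have \(\theta_U=a\deg f\), where \(a\) is the element of Proposition \ref{prop:gauss}.
\end{proof}

\subsection{Arbitrary representations}
We use Serre's induction theorem \cite{Se}: the group \(RO(G)\) is generated by the representations \(\Ind_K^GL\) with \(\dim L\leq2\).

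\begin{theorem}\label{thm:maps}
Every real representation of \(G\) is isomorphic to an \(E\)-representation \(V\) with the following property. For each integer \(n\equiv q\pmod m\), there is a \(G\)-map \(S(V)\to S(V^\sigma)\) with degree function \(H\mapsto n^{\half{\dim V^H}}\).
\end{theorem}
\begin{proof}
By Serre's theorem, the given representation equals \(U_+-U_-\) in \(RO(G)\), with \(U_+\) and \(U_-\) as in Proposition \ref{prop:monomial}. By Lemma \ref{lem:embed}, we may regard \(U_-\) as a subrepresentation of \(U_+\) over \(E\). Let \(V\) be its orthogonal complement. Take \(f_\pm\), \(g_\pm\) and \(a_\pm\) from Proposition \ref{prop:monomial}, and form the composite
\[
g\colon V^\sigma\oplus U_-\xrightarrow{\ 1\oplus f_-\ }V^\sigma\oplus U_-^\sigma=U_+^\sigma\xrightarrow{\ g_+\ }U_+=V\oplus U_- .
\]
This is a good map, with degree function \(e=\deg f_-\deg g_+\). By Corollary \ref{cor:sum}, we have \(\theta_{U_+}=a_0\theta_V\theta_{U_-}\) for some \(a_0\in A(G)\) with values prime to \(m\). Hence
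\[
a_0a_-\cdot e\,\theta_V=a_0\,\theta_V\,\theta_{U_-}\deg g_+=\theta_{U_+}\deg g_+=a_+\deg(g_+\circ f_+).
\]
The right hand side lies in \(A(G)\), because \(g_+\circ f_+\) is a self-map. Lemma \ref{lem:burnside}(2) now gives \(e\,\theta_V\in A(G)\).

The function \(c(H)=n^{\half{\dim V^H}}\) is congruent to \(\theta_V\) modulo \(m\), so \(ec\in A(G)\) as well. It is \(V\)-constant, and it equals \(1\) when \(\dim V^H\leq1\). Proposition \ref{prop:hopf} provides the map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
For one of the choices \(n=\pm k\), the congruences \(q\equiv n\pmod m\) and \(q\equiv1\pmod4\) are compatible. Indeed, if \(m\) is even then \(k\) is odd, and we take \(n\equiv1\pmod 4\). By Dirichlet's theorem there is a prime solution \(q\) that does not divide \(m\). Since \(V\) has a real character, \(\psi^qV\cong\psi^kV\). Now apply Theorem \ref{thm:maps}.
\end{proof}

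\section{The classification}

\begin{theorem}\label{thm:class}
Let \(V\), \(W\) and \(D\) be as in Theorem \ref{thm:B}.
\begin{enumerate}
\item We have \(V\simeq W\) if and only if there is an element \(a\in A^V(G)\) with \(|a|=D\).
\item The representations \(V\) and \(W\) are stably equivalent if and only if there is an element \(a\in A(G)\) with \(|a|=D\).
\end{enumerate}
\end{theorem}
\begin{proof}
Theorem \ref{thm:maps}, used as in the proof of Theorem \ref{thm:A}, gives an orientation of each pair \((V_i,\psi^{k_i}V_i)\) and a map between their spheres. Taking direct sums, we obtain an orientation of \((V,W)\) and a map \(f\colon S(V)\to S(W)\) with \(|\deg f|=D\). Theorem \ref{thm:A}, applied with inverses of the \(k_i\) modulo \(m\), gives a good map \(g\colon S(W)\to S(V)\). Put \(e=\deg g\), so that \(e\deg f\in A(G)\).

Suppose that \(h\colon S(V)\to S(W)\) is a \(G\)-homotopy equivalence, and put \(a=\deg h\deg f\). This function is \(V\)-constant and \(|a|=D\). Since \((\deg h)^2=1\), we have
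\[
(e\deg h)\,a=e\deg f\in A(G).
\]
The factor \(e\deg h\) lies in \(A(G)\) and has values prime to \(m\). So \(a\in A(G)\) by Lemma \ref{lem:burnside}(2).

Conversely, let \(a\in A^V(G)\) satisfy \(|a|=D\). The function \(c=(\deg f)/a\) is \(V\)-constant and has values \(\pm1\). Replacing \(a\) by \(-a\) if necessary, we may assume that \(c(G)=1\). Then \(c(H)=1\) whenever \(V^H=0\). Since \(a(ec)=e\deg f\), Lemma \ref{lem:burnside}(2) gives \(ec\in A(G)\). By Proposition \ref{prop:hopf}, \(c\) is the degree function of a \(G\)-map, and this map is a \(G\)-homotopy equivalence. This proves (1).

For (2), add a summand \(U\) to both sides with the integer \(k=1\). This does not change \(D\). We always have \(A^{V\oplus U}(G)\subseteq A(G)\). Equality holds when \(U\) is the regular representation, because every subgroup is then an isotropy group. So (2) follows from (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
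The function \(D\) is \(V\)-constant. So the \(V\)-constant functions \(a\) with \(|a|=D\) are exactly those of the form \(a(H)=\epsilon(\overline H)D(\overline H)\). Combine Theorem \ref{thm:class}(1) with Proposition \ref{prop:mobius}. For the stable statement, use Theorem \ref{thm:class}(2) and apply Proposition \ref{prop:mobius} to the regular representation.
\end{proof}

\begin{corollary}\label{cor:product}
Let \(R\) be an irreducible representation of \(G\). Then \(\Gamma(R)\) is a subgroup of \((\Z/m)^\times\), and
\[
\bigoplus_{j=1}^r\psi^{k_j}R\simeq\bigoplus_{j=1}^r\psi^{l_j}R\quad\Longleftrightarrow\quad\prod_{j=1}^r l_jk_j^{-1}\in\Gamma(R).
\]
The two sums are stably equivalent if and only if \(R\) and \(\psi^\kappa R\) are stably equivalent, where \(\kappa\) is this product.
\end{corollary}
\begin{proof}
We may assume that \(r\geq1\). The sums have the same isotropy groups as \(R\), and \(D(H)\equiv\kappa^{\half{\dim R^H}}\pmod m\). So the conditions of Theorem \ref{thm:class} are the same for the two sums as for the pair \((R,\psi^\kappa R)\). The set \(\Gamma(R)\) is closed under products because \(A^R(G)\) is a ring.
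\end{proof}

The relation \(R\oplus\psi^{kl}R\simeq\psi^kR\oplus\psi^lR\) is a special case. Its stable form is due to tom Dieck \cite{tD78}.

\section{Splitting and generating the equivalences}\label{sec:generators}

Homotopy equivalence is preserved by restriction, inflation and induction, and by passing to the fixed points of a normal subgroup. For induction, take the direct sum of the translates of an equivalence. Hence these four operations preserve \(RO_h\). Note also that \(V-W\in RO_h(G)\) if and only if \(V\) and \(W\) are stably equivalent.

\subsection{Cyclotomic groups}
Let \(B\) be cyclotomic, and let \(C\) be a cyclic normal subgroup equal to its own centraliser. A faithful linear character \(\chi\) of \(C\) has stabiliser \(C\) in \(B\). By Clifford theory, \(\Ind_C^B\chi\) is the only irreducible complex representation that lies over \(\chi\).

Let \(R\) be a faithful irreducible real representation of \(B\). Each non-trivial subgroup of \(C\) is normal in \(B\), and so fixes no non-zero vector of \(R\). Thus \(R\otimes\CC\) is a sum of representations \(\Ind_C^B\chi\) with \(\chi\) faithful. Mackey's formula gives
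\begin{equation}\label{eq:dims}
\dim R^H=\begin{cases}\dim R/|H| & H\cap C=1,\\ 0 & \text{otherwise.}\end{cases}
\end{equation}

\begin{proposition}\label{prop:cyclotomic}
If \(R\) and \(\psi^kR\) are stably equivalent, then \(R\simeq\psi^kR\).
\end{proposition}
\begin{proof}
By Theorem \ref{thm:class}(2), there is an element \(a\in A(B)\) with \(|a(H)|=k^{\half{\dim R^H}}\). For a subgroup \(N\subseteq C\), the function \(a_N(H)=a(HN)\) lies in \(A(B)\), since it is obtained from \(a\) by taking \(N\)-fixed points. If \(N\neq1\), its values are \(\pm1\) by \eqref{eq:dims}. Put
\[
a'=\prod_Na_N,
\]
where \(N\) runs over the subgroups of \(C\) of squarefree order, including \(N=1\). Then \(|a'|=|a|\).

Suppose that \(H\cap C\neq1\), and let \(P\subseteq H\cap C\) have prime order. Pair each \(N\) that does not contain \(P\) with \(NP\). The two factors in each pair take the same value \(\pm1\) at \(H\), so \(a'(H)=1\). As \(\overline H=B\) also meets \(C\) non-trivially, \(a'(H)=a'(\overline H)\). If \(H\cap C=1\), then \eqref{eq:dims} shows that \(\overline H=H\). Hence \(a'\in A^R(B)\), and Theorem \ref{thm:class}(1) applies.
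\end{proof}

\subsection{Abelian-by-supersolvable groups}
This class of groups is closed under subgroups and quotients. Each member \(G\) has an abelian normal subgroup \(C\) equal to its own centraliser. To see this, take \(C\) maximal among the abelian normal subgroups with supersolvable quotient. If the centraliser of \(C\) were larger, its image in \(G/C\) would contain a normal subgroup of \(G/C\) of prime order. The preimage of that subgroup would be abelian, contradicting maximality.

\begin{proposition}\label{prop:split}
Let \(G\) be abelian-by-supersolvable and let \(R\) be an irreducible representation. There are a cyclotomic subquotient \(B=K/N\), a faithful irreducible representation \(R_0\) of \(B\), and a homomorphism \(\pi\colon RO(G)\to RO(B)\) such that
\begin{enumerate}
\item \(R\cong\Ind_K^G\Inf_B^KR_0\),
\item \(\pi(\psi^kR)=\psi^kR_0\) for all \(k\) prime to \(m\),
\item \(\pi(R')=0\) for every irreducible \(R'\) that is not a Galois conjugate of \(R\), and
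\item \(\pi(RO_h(G))\subseteq RO_h(B)\).
\end{enumerate}
\end{proposition}
\begin{proof}
We use induction on \(m\). If \(R\) has a kernel \(M\neq1\), compose \(V\mapsto V^M\) with the homomorphism for the representation \(R\) of \(G/M\). So assume that \(R\) is faithful, and choose \(C\) as above.

Let \(J\subseteq C\) be a subgroup with \(C/J\) cyclic. For a representation \(V\), let \(V_J\) be the sum of the irreducible \(C\)-subrepresentations with kernel \(J\). Then \(V=\bigoplus_JV_J\), and \(G\) permutes these summands. The group \(N_G(J)\) normalises every subgroup between \(J\) and \(C\). M\"obius inversion gives
\[
V_J=\sum_{J\subseteq J'\subseteq C}\mu(|J':J|)\,V^{J'}\quad\text{in } RO(N_G(J)/J),
\]
where \(\mu\) is the M\"obius function of the integers. So \(V\mapsto V_J\) preserves \(RO_h\). It also commutes with each \(\psi^k\). If \(V\) is irreducible and \(V_J\neq0\), then \(V\cong\Ind_{N_G(J)}^GV_J\). In that case \(V_J\) is irreducible and determines \(V\).

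Suppose that \(C\) is cyclic. Take \(B=G\), \(R_0=R\) and \(\pi(V)=V_J\) with \(J=1\). An irreducible representation that is not killed by \(\pi\) is fixed by \(\pi\), and its complexification contains some \(\Ind_C^G\chi\) with \(\chi\) faithful. These representations form one Galois class, and it contains \(R\).

Suppose that \(C\) is not cyclic, and choose \(J\) with \(R_J\neq0\). Then \(J\neq1\), so \(N_G(J)/J\) is smaller than \(G\). Compose \(V\mapsto V_J\) with the homomorphism for the representation \(R_J\) of \(N_G(J)/J\).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
Corollary \ref{cor:product} shows that (3) implies (1), and (1) implies (2). Assume (2). Then \(v_i=w_i\) by Lemma \ref{lem:galois}. Fix \(i\), apply Proposition \ref{prop:split} to \(R_i\), and let \(\kappa=\prod_jl_{ij}k_{ij}^{-1}\). Since \(\pi(V-W)\in RO_h(B)\), the representations \(\bigoplus_j\psi^{k_{ij}}R_0\) and \(\bigoplus_j\psi^{l_{ij}}R_0\) are stably equivalent. By Corollary \ref{cor:product} and Proposition \ref{prop:cyclotomic}, we have \(R_0\simeq\psi^\kappa R_0\). Inflating and inducing gives \(R_i\simeq\psi^\kappa R_i\), which is (3).
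\end{proof}

\subsection{Generators for an arbitrary group}
We use Solomon's induction theorem \cite[Theorem 8.10]{Is}: the trivial representation is an integral combination \(\sum_Hn_H\R[G/H]\) in which every \(H\) is hyperelementary.

\begin{proof}[Proof of Theorem \ref{thm:C}]
The listed elements lie in \(RO_h(G)\), by Corollary \ref{cor:product}. Conversely, let \(x\in RO_h(G)\). By Solomon's theorem,
\[
x=\sum_Hn_H\Ind_H^G\Res_H^Gx,
\]
and each \(\Res_H^Gx\) lies in \(RO_h(H)\). So we may assume that \(G\) is hyperelementary. Then \(G\) is abelian-by-supersolvable and its subquotients are hyperelementary.

Apply Proposition \ref{prop:split} to one member of each Galois class of irreducible representations. This writes \(x\) as a sum of terms \(\Ind_K^G\Inf_B^K(y)\), where
\[
y=\pi(x)=\sum_kn_k\psi^kR_0\in RO_h(B).
\]
Lemma \ref{lem:galois} gives \(\sum_kn_k=0\). Corollary \ref{cor:product} and Proposition \ref{prop:cyclotomic} show that \(\kappa=\prod_kk^{n_k}\) lies in \(\Gamma(R_0)\). Modulo the generators of the first kind, \(k\mapsto\psi^kR_0-R_0\) is a homomorphism, so \(y\) is congruent to \(\psi^\kappa R_0-R_0\). This is a generator of the second kind.
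\end{proof}

\section{Examples}

We now evaluate the congruences of Theorem \ref{thm:B} in some small cases. Changing all the signs at once has no effect, so we take \(\epsilon(G)=1\). Write \(b(H)\) for the sum that appears in the theorem. It can be computed from the top down, by the rule
\[
b(H)=\epsilon(H)D(H)-\sum_{H\subsetneq K\in\Iso(V)}b(K).
\]

\begin{ex}
If \(G\) acts freely on a non-empty sphere \(S(V)\), then \(\Iso(V)=\{1,G\}\), and the only condition is \(D(1)\equiv\pm1\pmod m\). For a cyclic group this is \eqref{eq:lens}.
\end{ex}

The next example has fixed spaces of odd dimension, so the integer part in the exponent matters.

\begin{ex}
Let \(G=A_5\) and let \(R\) be its action on \(\R^3\) by rotations of the icosahedron. Apart from \(1\) and \(G\), the isotropy groups are \(15\) groups of order \(2\), \(10\) of order \(3\) and \(6\) of order \(5\). Each fixes a line and has a Weyl group of order \(2\), so its congruence holds automatically. Write \(\epsilon_r\) for the sign at the groups of order \(r\). For the pair \((R,\psi^kR)\), the remaining condition is
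\[
\epsilon_1k-15\epsilon_2-10\epsilon_3-6\epsilon_5+30\equiv0\pmod{60}.
\]
It can always be solved modulo \(4\) and modulo \(3\), and it can be solved modulo \(5\) exactly when \(k\equiv\pm1\pmod5\). So \(R\) is not homotopy equivalent to the other irreducible representation \(R'=\psi^7R\) of dimension three. By Corollary \ref{cor:product}, \(R\oplus R\simeq R'\oplus R'\).
\end{ex}

Distinct absolutely irreducible real representations can be homotopy equivalent.

\begin{ex}
Let \(G=C_{65}\rtimes C_4\), where a generator of \(C_4\) acts by the power \(8\). A faithful irreducible representation \(R\) is induced from a plane representation of the dihedral subgroup of order \(130\). It is absolutely irreducible of dimension four. The isotropy groups other than \(1\) and \(G\) are \(65\) groups of order \(2\), which fix planes, and \(65\) groups of order \(4\), which fix lines. Each of the former lies in one of the latter. Their Weyl groups have orders \(2\) and \(1\), so their congruences hold automatically. The condition at the trivial group is
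\[
\epsilon_1k^2-1-65(\epsilon_2k-1)\equiv0\pmod{260}.
\]
We can solve it modulo \(4\) by choosing \(\epsilon_2\). Hence \(R\simeq\psi^kR\) if and only if \(k^2\equiv\pm1\pmod{65}\). On the other hand, \(R\cong\psi^kR\) only for \(k\equiv\pm1,\pm8\pmod{65}\). So \(k=51\) gives two non-isomorphic linear actions on \(S^3\) that are \(G\)-homotopy equivalent.
\end{ex}

In our last example the signs at different orbit types constrain one another.

\begin{ex}
Let \(n=p_1p_2p_3\) be a product of distinct odd primes. Let \(\delta_i\in(\Z/n)^\times\) be \(1\) modulo \(p_i\) and \(-1\) modulo the other two primes. Put \(\Delta=\{1,\delta_1,\delta_2,\delta_3\}\) and \(G=C_n\rtimes\Delta\). A faithful irreducible representation \(R\) has dimension eight. By \eqref{eq:dims}, its isotropy groups are \(1\), \(G\), the \(n\) conjugates of \(\Delta\), and the \(n/p_i\) conjugates of \(\langle\delta_i\rangle\) for each \(i\). The group \(\Delta\) is its own normaliser. The group \(\langle\delta_i\rangle\) lies in \(p_i\) conjugates of \(\Delta\) and has a Weyl group of order \(2p_i\).

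Write \(\epsilon_i=\epsilon(\langle\delta_i\rangle)\) and \(\epsilon_0=\epsilon(1)\). For the pair \((R,\psi^kR)\) we find
\[
b(\Delta)=\epsilon(\Delta)k-1,\qquad b(\langle\delta_i\rangle)=\epsilon_ik^2-1-p_i\,b(\Delta).
\]
The congruence at \(\langle\delta_i\rangle\) says that \(k^2\equiv\epsilon_i\pmod{p_i}\). The congruence at the trivial group is
\[
\epsilon_0k^4-1-\sum_{i=1}^3\frac n{p_i}(\epsilon_ik^2-1)+2n\,b(\Delta)\equiv0\pmod{4n}.
\]
Given the previous conditions, it says that \(\epsilon_0=1\) modulo \(n\), and then that \(\epsilon_1\epsilon_2\epsilon_3=1\) modulo \(4\). We conclude that
\[
R\simeq\psi^kR\quad\Longleftrightarrow\quad k^2\bmod n\ \text{ lies in }\Delta,
\]
whereas \(R\cong\psi^kR\) if and only if \(k\bmod n\) lies in \(\pm\Delta\). For \(n=5\cdot13\cdot17\), each homotopy class of faithful irreducible representations therefore contains four isomorphism classes.
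\end{ex}

\end{document}
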